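\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[The realization problem for branch sets]{Acyclic Coverings and the Realization Problem for Branch Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a seven-sheeted covering between acyclic open manifolds, and an acyclic continuum in the base whose preimage is again an acyclic continuum. By collapsing copies of these continua, we determine which spaces are branch sets when the ambient dimension is allowed to be large.

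There are two applications. First, a nonempty compact metrizable space is homeomorphic to the branch set of a discrete open map $S^n\to S^n$, for some $n\ge3$, if and only if it is finite-dimensional and has no isolated points. Every such subset of $S^m$ occurs for all $n\ge m+5$. Second, a nonempty compact metric space is bi-Lipschitz equivalent to the branch set of a BLD branched covering between Ahlfors regular, linearly locally contractible geodesic $n$-spheres, for some $n\ge3$, if and only if it is doubling and has no isolated points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the oldest tools for studying coverings is the Euler characteristic. A $d$-sheeted covering $W'\to W$ of finite complexes satisfies
\begin{equation}\label{eq:euler}
\chi(W')=d\,\chi(W),
\end{equation}
so that $W$ and $W'$ cannot both be acyclic when $d>1$. In the form of the Riemann--Hurwitz formula, the same identity restricts the branching of simplicial maps. We will see that \eqref{eq:euler} fails for certain open manifolds, and that this failure lets a map between spheres branch on an almost arbitrary space.

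\subsection{An acyclic covering}

The manifolds we need are built from nested thickenings of $2$-complexes.

\begin{definition}\label{def:tower}
An \emph{acyclic tower} is a smooth manifold $W$ without boundary, with compact connected codimension zero submanifolds $U_k$, $k\in\Z$, such that:
\begin{enumerate}
\item[(T1)] $U_{k+1}\subset\Int U_k$ and $\bigcup_kU_k=W$;
\item[(T2)] $U_k$ is a regular neighborhood of a finite $2$-complex $\Sigma_k$, and $H_1(U_k)=0$;
\item[(T3)] the inclusion $U_{k+1}\subset U_k$ is an isomorphism on $\pi_1$ and is zero on $H_2$.
\end{enumerate}
The \emph{core} of the tower is the continuum $E=\bigcap_kU_k$.
\end{definition}

Passing to direct limits shows that $W$ is acyclic, hence orientable, and that $E$ has the \v Cech cohomology of a point.

\begin{theorem}[Acyclic covering]\label{thm:tower}
For every $p\ge5$ there are a $p$-dimensional acyclic tower $(W,(U_k))$ and a connected seven-sheeted covering $\varpi\colon W'\to W$ such that $(W',(\varpi^{-1}U_k))$ is also an acyclic tower. Moreover, there is a diffeomorphism $\Phi$ of $W$ with $\Phi(U_k)=U_{k+1}$ for all $k$.
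\end{theorem}

\subsection{First geometric application: the topology of branch sets}

A \emph{branched covering} is a continuous, discrete and open map $f$. Its \emph{branch set} $\B_f$ consists of the points at which $f$ is not a local homeomorphism. On surfaces $\B_f$ is discrete, by Sto\"\i low's theorem. In higher dimensions the study of $\B_f$ goes back to Church and Hemmingsen \cite{CH60}, and its basic existence question is the following.

\smallskip
\noindent\textbf{Realization problem.} \emph{Which compact spaces are branch sets of branched coverings between manifolds of dimension $n\ge3$?}
\smallskip

Several restrictions are known. The Chernavski\u\i--V\"ais\"al\"a theorem \cite{Va66} gives $\dim\B_f\le n-2$. For the orbit map of an action of prime order, Smith theory forces $\B_f$ to be a union of cohomology manifolds. Aaltonen and Pankka \cite{AP17} proved that the local monodromy group is perfect wherever the image of the branch set has local dimension less than $n-2$. Kauranen, Luisto and Tengvall \cite{KLT22} and Zhong \cite{Zh26} ruled out nonempty compact branch sets for proper maps of a ball onto a Euclidean domain, for $n=3$ and $n\ge5$ respectively.

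On the side of existence there are particular examples. Simplicial maps branch on polyhedra of codimension two. Heinonen and Rickman \cite{HR98,HR02} constructed maps of $S^3$ whose branch sets contain wild Cantor sets. Multiple suspensions of the universal covering of the Poincar\'e sphere branch on spheres of codimension four; see Church and Timourian \cite{CT78} and the accounts in \cite{AP17,He02}.

Call a space \emph{perfect} if it is nonempty, compact and has no isolated points. Our main result says that in codimension at least five every perfect set occurs.

\begin{theorem}\label{thm:top}
Let $K\subset S^m$ be perfect and let $n\ge m+5$. There is a branched covering $f\colon S^n\to S^n$ of degree seven whose branch set is homeomorphic to $K$. Moreover, $f^{-1}(f(x))=\{x\}$ for every $x\in\B_f$.
\end{theorem}

This solves the realization problem when the dimension is not prescribed.

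\begin{corollary}\label{cor:top}
A nonempty compact metrizable space $K$ is homeomorphic to the branch set of a branched covering $S^n\to S^n$, for some $n\ge3$, if and only if it is finite-dimensional and has no isolated points. In that case every $n\ge2\dim K+6$ will do.
\end{corollary}

\subsection{Second geometric application: the metric type of branch sets}

The problem has a metric counterpart. Heinonen \cite[Section 3]{He02} drew attention to the lack of any description of the geometry of branch sets of quasiregular maps; see \cite{KLT22} for the formulation on metric manifolds. Following Heinonen and Rickman \cite{HR02}, the usual setting is that of Ahlfors regular, linearly locally contractible manifolds and maps of bounded length distortion (BLD). The known results here concern the position of $\B_f$ in the ambient space. Thus $\B_f$ has Hausdorff dimension less than $n$, by Bonk and Heinonen \cite{BH04} in $\R^n$ and by the porosity theorem of Guo and Williams \cite{GW} in metric manifolds.

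We determine the possible intrinsic geometries of $\B_f$. A map is \emph{$1$-BLD} if it preserves the length of every path.

\begin{theorem}\label{thm:metric}
For a nonempty compact metric space $K$ the following are equivalent.
\begin{enumerate}
\item[(i)] $K$ is doubling and has no isolated points.
\item[(ii)] For some $n\ge3$, $K$ is bi-Lipschitz equivalent to the branch set of a branched covering between Ahlfors $n$-regular metric $n$-spheres.
\item[(iii)] For every sufficiently large $n$ there are geodesic, Ahlfors $n$-regular, linearly locally contractible metric $n$-spheres $X$, $Y$ and a $1$-BLD branched covering $f\colon X\to Y$ of degree seven, such that $\B_f$ and $f(\B_f)$ are bi-Lipschitz equivalent to $K$.
\end{enumerate}
The threshold for $n$ in (iii) depends only on the doubling constant of $K$. If $K\subset S^m$, then every $n\ge m+5$ will do.
\end{theorem}

The maps in (iii) have linear dilatation $1$ at every point, so they are quasiregular in the metric sense. We do not claim that they can be made quasiregular for the round metric. Nor do we claim that the bound $m+5$ is optimal.

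\subsection{Novelty of the method}

The results are related as follows:
\[
\text{acyclic covering}\quad\Longrightarrow\quad
\begin{cases}
\text{topological classification of branch sets},\\
\text{bi-Lipschitz classification of branch sets}.
\end{cases}
\]
We indicate for each part what is new and what is borrowed.

\smallskip
(1) A finite $2$-complex and its cover must carry some second homology, by \eqref{eq:euler}. We find a self-map that kills this homology in both at once and does not change the fundamental group. It exists because the integer matrices with zero row and column sums form a projective module over the ring spanned by the even permutation matrices. Iterating the map is a form of the Eilenberg swindle.

\smallskip
(2) Collapsing acyclic compacta to obtain homology manifolds is a known technique; see Daverman and Walsh \cite{DW83}. The use of many parallel copies to obtain disjoint disks comes from Cannon's work on the double suspension \cite{Ca78,Ca79}. The new point is that, by Theorem~\ref{thm:tower}, one can collapse in the source and the target of an \emph{unbranched} covering simultaneously. The map then branches exactly where we collapse, and the set of collapsed copies can be chosen freely.

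\smallskip
(3) The metric on $Y$ is modelled on the self-similar metrics of Semmes \cite{Se96a}, with a scale that now depends on the distance to $K$. The passage from Euclidean sets to doubling spaces uses Semmes's weight \cite{Se93}. The metric on $X$ is the pullback length metric, which we estimate by the finite-sheet argument of Guo and Williams \cite{GW}.

\medskip
\textbf{Structure.} Section~\ref{sec:prelim} states the results that we quote. Theorem~\ref{thm:tower} is proved in Section~\ref{sec:tower}, Theorem~\ref{thm:top} in Section~\ref{sec:top}, and Theorem~\ref{thm:metric} in Section~\ref{sec:metric}, which ends with examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Isolated branch points}

The necessary condition in our theorems is classical. We include its proof.

\begin{lemma}\label{lem:isolated}
The branch set of a branched covering between $n$-manifolds, $n\ge3$, has no isolated points.
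\end{lemma}

\begin{proof}
Suppose that $x$ is isolated in $\B_f$. Choose a normal neighborhood of $x$ \cite{Va66}: a connected open set $U$ that is mapped properly onto an open ball $D$ and satisfies $U\cap f^{-1}(f(x))=U\cap\B_f=\{x\}$. Then $U\setminus\{x\}\to D\setminus\{f(x)\}$ is a proper local homeomorphism, hence a covering. Its source is connected and its target is simply connected. So $f|_U$ is open and injective, a contradiction.
\end{proof}

\subsection{Recognition of spheres}

Coefficients are in $\Z$ unless indicated. Cohomology is \v Cech cohomology, which agrees with singular cohomology on absolute neighborhood retracts (ANRs). If the singular cohomology groups of a pair are finitely generated, then so are its homology groups \cite[Proposition 3F.12]{Ha02}, and the universal coefficient theorem computes them. We quote four theorems.

\begin{enumerate}
\item[(R1)] (Vietoris--Begle \cite[Section 6.9]{Sp66}.) Let $q$ be a proper surjection of locally compact metrizable spaces whose fibers have the cohomology of a point. Then $q$ induces isomorphisms on the cohomology of pairs of open sets and on compactly supported cohomology.
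\item[(R2)] (Hurewicz \cite{Hu35}.) Let $Y$ be a finite-dimensional compact metrizable space. Suppose that every neighborhood $V$ of every point contains a simply connected neighborhood $V_1$ of that point for which $\tilde H^*(V)\to\tilde H^*(V_1)$ is zero. Then $Y$ is an ANR.
\item[(R3)] (Quinn \cite{Qu83,Qu87}, Edwards \cite{Ed80}.) Let $Y$ be a connected finite-dimensional ANR homology $n$-manifold, $n\ge5$, with a nonempty open subset that is a manifold. Suppose that $Y$ has the \emph{disjoint disks property}: any two maps $D^2\to Y$ can be uniformly approximated by maps with disjoint images. Then $Y$ is a manifold.
\item[(R4)] (Newman \cite{Ne66}.) A closed simply connected $n$-manifold, $n\ge5$, with the homology of $S^n$ is homeomorphic to $S^n$.
\end{enumerate}

In (R2), the cohomological hypothesis implies homological local connectedness in all degrees \cite[Section V.12]{Bre97}. Hurewicz's theorem upgrades this, for an $LC^1$ space, to $LC^k$ for all $k$, and a finite-dimensional compactum with this property is an ANR \cite[Chapter V]{Bo67}.

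\subsection{Doubling, regularity and contractibility}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the points and scales involved, and $A\approx B$ if $A\lesssim B\lesssim A$. The letters $c$ and $C$ denote small and large positive constants of this kind.

A metric space is \emph{doubling} if each ball is covered by a bounded number of balls of half the radius. It is \emph{Ahlfors $n$-regular} if it has a Borel measure $\mu$ with $\mu(B(x,r))\approx r^n$ for all $0<r\le\diam$. Subsets of such a space are doubling. A compact space is \emph{linearly locally contractible} if there are $C$ and $r_0>0$ such that $B(x,r)$ contracts in $B(x,Cr)$ whenever $r\le r_0$. We quote two theorems.

\begin{enumerate}
\item[(M1)] (Assouad \cite{As83}.) If $(K,d_0)$ is doubling, then $(K,d_0^{1/2})$ has a bi-Lipschitz embedding into $\R^m$, where $m$ depends only on the doubling constant.
\item[(M2)] (Semmes \cite[Appendix B]{Se96b}.) An Ahlfors $n$-regular, linearly locally contractible metric $n$-sphere is quasiconvex. That is, its metric is bi-Lipschitz equivalent to the associated length metric.
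\end{enumerate}

\section{The acyclic covering}\label{sec:tower}

\subsection{The monodromy group}

By Schur \cite{Sc11}, $H_2(A_6)\cong H_2(A_7)\cong\Z/6$. Let $G$ be the universal central extension of the alternating group $A_7$, and let $G_0\subset G$ be the preimage of the point stabilizer $A_6$. Then $\Z[G/G_0]=\Z^7$ is the permutation module, with basis $e_1,\dots,e_7$. Let $I\subset\Z^7$ be the submodule of vectors with sum zero. We use \cite{Bro82} for group homology.

\begin{lemma}\label{lem:group}
For $i=1,2$ we have $H_i(G)=H_i(G_0)=H_i(G;I)=0$.
\end{lemma}

\begin{proof}
A universal central extension has $H_1=H_2=0$. Since $[A_7:A_6]=7$, the transfer shows that $H_2(A_6)\to H_2(A_7)$ is onto, and hence an isomorphism. This homomorphism classifies the central extension $G_0\to A_6$, which is therefore universal too.

Next, $H_3(G_0)\to H_3(G)$ is onto. By the transfer, it suffices to show that the finite group $H_3(G)$ has no $7$-torsion. Its $7$-primary part is the image of $H_3(P)\cong\Z/7$, where $P$ is a Sylow subgroup of order $7$. The permutation $x\mapsto2x$ of $\Z/7$ is even and conjugates the cycle $x\mapsto x+1$ to its square. So some element of $G$ acts on $P$ by squaring, and on $H_3(P)$ by multiplication by $4$. Conjugation is trivial on $H_3(G)$. Thus the image of $H_3(P)$ is killed by $3$, and is zero.

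Finally, $H_*(G;\Z^7)=H_*(G_0)$, so we have the exact sequence
\[
H_{i+1}(G_0)\to H_{i+1}(G)\to H_i(G;I)\to H_i(G_0).
\]
For $i=1,2$ the first arrow is onto and the last group is zero.
\end{proof}

Let $R$ be the image of $\Z G$ in the ring of $7\times7$ integer matrices. Let $R_0$ be the group of all integer matrices whose row and column sums are zero.

\begin{lemma}\label{lem:ring}
The augmentation ideal of $\Z G$ maps onto $R_0$. As a right $R$-module, $R_0$ is projective. With $G$ acting by left multiplication, $H_i(G;R)=0$ for $i=1,2$.
\end{lemma}

\begin{proof}
We first show that $R$ contains all transposition matrices. Compute modulo the additive group $R$. For disjoint transpositions, $\tau+\tau'=1+\tau\tau'\equiv0$. Applying this to three pairwise disjoint transpositions gives $2\tau\equiv0$. Also
\[
-3\,(45)\equiv(12)+(13)+(23)=1+(123)+(132)\equiv0.
\]
Hence $(45)\equiv0$, and by symmetry every transposition lies in $R$.

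So $R$ contains every permutation matrix $\sigma$, and with it the matrices
\[
\sigma\bigl(1-(kl)\bigr)=(e_{\sigma(k)}-e_{\sigma(l)})(e_k-e_l)^{T},
\]
which span $R_0$. Thus $R=\Z\cdot1\oplus R_0$, and the first assertion follows.

As a right module, $R_0=\bigoplus_{j=1}^6(e_j-e_7)I^T$ is a sum of six copies of $I^T$. The matrix $\epsilon=(e_1-e_2)(e_1-e_3)^T$ is idempotent, and $\epsilon R\cong I^T$. Hence $R_0$ is projective. As a left module, $R_0\cong I^6$. Lemma~\ref{lem:group} and the sequence $0\to I^6\to R\to\Z\to0$ give the last assertion.
\end{proof}

\subsection{A self-map that kills homology}

Let $L$ be the $2$-complex of a finite presentation of $G$. Let $L'\to L$ be the seven-sheeted covering corresponding to $G_0$. By Lemma~\ref{lem:group}, $H_1(L)=H_1(L')=0$.

\begin{proposition}\label{prop:selfmap}
There is a map $\varphi\colon L\to L$, equal to the identity on the $1$-skeleton, such that $\varphi$ is zero on $H_2(L)$ and a lift of $\varphi$ is zero on $H_2(L')$.
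\end{proposition}

\begin{proof}
Let $C_2\to C_1\to C_0=\Z G$ be the cellular chain complex of the universal cover of $L$, regarded as a complex of free right $\Z G$-modules. The kernel of the first map is $\pi_2(L)$. Put $\bar C_i=C_i\otimes_{\Z G}R$ and $Z=\ker(\bar C_2\to\bar C_1)$.

Since $C_*$ is the beginning of a free resolution, Lemma~\ref{lem:ring} gives two facts. The sequence
\[
\bar C_2\to\bar C_1\to R_0\to0
\]
is exact, because $H_1(G;R)=0$. Every element of $Z$ has the form $s\otimes1$ with $s\in\pi_2(L)$, because $H_2(G;R)=0$ and $\Z G\to R$ is onto.

As $R_0$ is projective, the image of $\bar C_2$ is a direct summand of $\bar C_1$, and is itself projective. Therefore
\[
\bar C_2=Z\oplus Q,
\]
where $Q$ maps isomorphically onto a direct summand of $\bar C_1$.

Let $c_1,\dots,c_r$ be the basis of $C_2$ given by the $2$-cells. Choose $s_i\in\pi_2(L)$ so that $s_i\otimes1$ is the $Z$-component of $c_i\otimes1$. Define $\varphi$ to be the identity on the $1$-skeleton and, on the $i$th cell, the characteristic map with the sphere $-s_i$ added to it. Then $\varphi$ acts on $C_2$ by $c_i\mapsto c_i-s_i$. On $\bar C_2$ it is the projection onto $Q$.

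The cellular chain complexes of $L$ and $L'$ are $\bar C_*\otimes_RM$, for $M=\Z$ and $M=\Z^7$ respectively. Since $Q\to\bar C_1$ is split injective, the group of $2$-cycles is $Z\otimes_RM$. The projection annihilates this group.
\end{proof}

\subsection{Proof of the acyclic covering theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Replace $L$ by a homotopy equivalent simplicial $2$-complex, embedded in $\R^p$. Let $U$ be a smooth regular neighborhood of it. We regard $\varphi$ as a map $U\to\Int U$.

The manifold $U$ is parallelizable, connected and has nonempty boundary. By the immersion theorem in equal dimensions \cite{Hi61,Ph67}, $\varphi$ is homotopic to an immersion. Since $2+2<p$, a small perturbation makes the immersion injective on $L$, and hence an embedding on a neighborhood of $L$. The manifold $U$ can be isotoped into this neighborhood. We obtain a smooth embedding $\Phi\colon U\to\Int U$ homotopic to $\varphi$.

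Let $W$ be the direct limit of $U\xrightarrow{\Phi}U\xrightarrow{\Phi}\cdots$, and identify $U$ with the first term. Applying $\Phi$ in each term extends it to a diffeomorphism of $W$. Put $U_k=\Phi^k(U)$. Each inclusion $U_{k+1}\subset U_k$ is a copy of $\Phi\colon U\to U$. So (T1)--(T3) hold, by Proposition~\ref{prop:selfmap}, and $\pi_1(W)=G$.

Let $\varpi\colon W'\to W$ be the covering corresponding to $G_0$. Each $\varpi^{-1}U_k$ is a connected regular neighborhood of a copy of $L'$. Since $\Phi$ induces an inner automorphism of $G$, it lifts to a diffeomorphism of $W'$. Each inclusion $\varpi^{-1}U_{k+1}\subset\varpi^{-1}U_k$ is therefore a copy of a map homotopic to a lift of $\varphi$. Any two lifts differ by a deck transformation, so Proposition~\ref{prop:selfmap} gives (T3) for $W'$ as well.
\end{proof}

\section{Geometric application I: the topology of branch sets}\label{sec:top}

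\subsection{Collapsing a family of cores}\label{subsec:collapse}

Fix $m\ge1$, $p\ge5$, $n=m+p$ and a perfect set $K\subset S^m=\R^m\cup\{\infty\}$. After a M\"obius transformation, which is bi-Lipschitz on $S^m$, we may assume that $0,\infty\in K$. Put $K_0=K\setminus\{\infty\}$.

Let $(W,(U_k))$ be any $p$-dimensional acyclic tower, with core $E$, and put $N=W\times\R^m$. For each $a\in K_0$, collapse $E\times\{a\}$ to a point, which we again call $a$. Let $q\colon N\to Y_0$ be the quotient map. It is proper, so the one-point compactification
\[
Y=Y_0\cup\{\infty\}
\]
is a compact metrizable space. It contains $K$ as a closed subset, and $Y\setminus K=N\setminus(E\times K_0)$ is a dense open smooth $n$-manifold. By the sum theorem, $\dim Y=n$.

For $k\in\Z$ and $a\in K_0$ define
\[
V_k(a)=q\bigl(\Int U_k\times B(a,2^{-k})\bigr),\qquad
V_k(\infty)=Y\setminus q\bigl(U_{-k}\times\overline B(0,2^k)\bigr).
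\]
For each $a\in K$, the open sets $V_k(a)$ decrease with $k$ and form a neighborhood basis at $a$. Our goal is the following statement.

\begin{proposition}\label{prop:sphere}
The space $Y$ is homeomorphic to $S^n$. For all $a\in K$ and $k\in\Z$, the set $V_k(a)$ is connected and the inclusion $V_{k+1}(a)\subset V_k(a)$ is null-homotopic.
\end{proposition}

\subsection{Loops and disks}

\begin{lemma}\label{lem:pi1}
Let $V$ be $Y$ or one of the sets $V_k(a)$. Then $V\setminus K$ is connected, and the projection to $W$ induces an isomorphism $\pi_1(V\setminus K)\cong\pi_1(W)$.
\end{lemma}

\begin{proof}
Put $O=q^{-1}(V\cap Y_0)$. This set is connected and $\pi_1(O)\cong\pi_1(W)$. For $V=Y$ and for $a\ne\infty$, this is immediate from (T3). For $a=\infty$ it follows from general position, since $N\setminus O$ is a regular neighborhood of the $2$-complex $\Sigma_{-k}\times\{0\}$.

It remains to show that the pair $(O,O\setminus(E\times K_0))$ is $2$-connected. Let $g=(g_1,g_2)\colon D^i\to O$, $i\le2$, be a map with $g(\partial D^i)$ disjoint from $E\times K_0$. The set $T=g_2(g^{-1}(E\times K_0))$ is compact. Since $O$ is a union of fibers of $q$, we have $E\times T\subset O\setminus g(\partial D^i)$.

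Choose a continuous $\eta\colon\R^m\to[0,1]$ that equals $1$ on an open neighborhood $T'$ of $T$ and is supported in a small compact neighborhood of $T$. By compactness, for large $j$,
\[
U_j\times\operatorname{supp}\eta\subset O\setminus g(\partial D^i),\qquad
g_2\bigl(g^{-1}(U_j\times K_0)\bigr)\subset T'.
\]
Both conditions persist under small perturbations of $g_1$. As $2+2<p$, we may therefore assume that $g_1$ misses $\Sigma_j$.

Let $h_t$ be a strong deformation retraction of $W\setminus\Sigma_j$ onto $W\setminus\Int U_j$ that keeps $U_j\setminus\Sigma_j$ in $U_j$. Then $(h_{t\eta(g_2)}(g_1),g_2)$ is a homotopy in $O$ that is stationary on $\partial D^i$. At $t=1$ it misses $\Int U_j\times K_0$, which contains $E\times K_0$.
\end{proof}

\begin{lemma}\label{lem:disk}
Let $V$ be as in Lemma~\ref{lem:pi1}, and let $b$ be any point of $V\cap K$. Every loop in $V\setminus K$ bounds a singular disk in $(V\setminus K)\cup\{b\}$ that passes through $b$.
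\end{lemma}

\begin{proof}
Choose $j$ with $V_j(b)\subset V$. By Lemma~\ref{lem:pi1}, the inclusions
\[
V\setminus K\supset V_j(b)\setminus K\supset V_{j+1}(b)\setminus K\supset\cdots
\]
are isomorphisms on $\pi_1$. So the loop can be homotoped within each of these sets into the next. The concatenated homotopies converge to $b$ and form the required disk.
\end{proof}

Call the sets $Y$, $V_k(a)$ and the open coordinate balls of $Y\setminus K$ \emph{special}. They form a basis of $Y$. If $V$ is special, then $V\setminus K$ is path connected and each of its loops is null-homotopic in $V$. Fix any compatible metric on $Y$ for the next two proofs.

\begin{lemma}\label{lem:simply}
Every special set $V$ is simply connected.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:disk} shows that $V$ is path connected. Let $\alpha\colon S^1\to V$ be a loop. Tile $S^1\times[0,1)$ by rectangles whose diameters tend to zero as they approach $S^1\times\{1\}$. Send each vertex $(\theta,t)$ to a point of $V\setminus K$ within distance $1-t$ of $\alpha(\theta)$.

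We extend this map first over the edges and then over the rectangles. For each such cell, choose a special set $V_1\subset V$ containing the image of its boundary. We require that $\diam V_1$ exceed the infimum over all possible choices by at most the diameter of the cell. Map an edge into $V_1\setminus K$, and map a rectangle into $V_1$.

Since $\alpha(S^1)$ is compact and the special sets form a basis, $\diam V_1$ tends to zero as the cell approaches $S^1\times\{1\}$. So the map extends continuously by $\alpha$ on $S^1\times\{1\}$. Thus $\alpha$ is freely homotopic in $V$ to a loop in $V\setminus K$, and that loop is null-homotopic in $V$.
\end{proof}

The next lemma is the only place in the proof of Proposition~\ref{prop:sphere} where we use that $K$ has no isolated points.

\begin{lemma}\label{lem:ddp}
The space $Y$ has the disjoint disks property.
\end{lemma}

\begin{proof}
Let $g\colon D^2\to Y$ be a map and let $S\subset K$ be finite. We claim that $g$ can be approximated by maps whose images meet $K$ in a finite set disjoint from $S$.

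Take a fine triangulation of $D^2$ and move the images of the vertices slightly into $Y\setminus K$. Map each edge into $V\setminus K$ for a small special set $V$. The boundary of each triangle then lies in $V\setminus K$ for some small special $V$. If $V$ is a coordinate ball, fill in the triangle there. Otherwise $V\cap K$ is a nonempty open subset of $K$, hence infinite, and we apply Lemma~\ref{lem:disk} with $b\in(V\cap K)\setminus S$. This proves the claim.

Given two maps $g,g'\colon D^2\to Y$, apply the claim to $g$ with $S=\emptyset$, and then to $g'$ with $S=g(D^2)\cap K$. The two images now meet in a compact subset of the manifold $Y\setminus K$. General position removes this intersection, since $n\ge5$.
\end{proof}

\subsection{Cohomology and recognition}

\begin{lemma}\label{lem:cohomology}
Let $a\in K$.
\begin{enumerate}
\item[(i)] Both $\tilde H^*(Y)$ and $H^*(Y,Y\setminus\{a\})$ are $\Z$ in degree $n$ and zero in all other degrees.
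\item[(ii)] $\tilde H^*(V_k(a))$ is free, finitely generated and concentrated in one degree, namely $2$ if $a\ne\infty$ and $n-3$ if $a=\infty$. Its restriction to $V_{k+1}(a)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $q$ satisfies (R1), and $N$ is an acyclic orientable manifold. Hence $Y_0$ is acyclic, and
\[
\tilde H^j(Y)=H^j_c(Y_0)\cong H^j_c(N)\cong H_{n-j}(N).
\]
This proves the statements in (i) about $Y$ and about $a=\infty$. For $a\in K_0$, excision and (R1) identify $H^*(Y,Y\setminus\{a\})$ with the cohomology of the pair $(N,N\setminus(E\times\{a\}))$. By Alexander duality, the $j$th homology group of this pair is $H^{n-j}(E)$. This completes (i).

For $a\in K_0$ we have $H^*(V_k(a))\cong H^*(U_k)$, so (ii) follows from (T2) and (T3). For $a=\infty$, put $N_k=U_{-k}\times\overline B(0,2^k)$. Excision, (R1) and duality give isomorphisms
\[
H^j(Y,V_k(\infty))\cong H^j(N,N\setminus N_k)\cong H_{n-j}(N_k)\cong H_{n-j}(U_{-k})
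\]
that are compatible with the inclusions. In degree $n$ this group maps isomorphically onto $H^n(Y)\cong H_0(N)$. The exact sequence of the pair now gives $\tilde H^j(V_k(\infty))\cong\tilde H_{n-j-1}(U_{-k})$, and we use (T2) and (T3) again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
By Lemmas~\ref{lem:simply} and~\ref{lem:cohomology}(ii), the hypothesis of (R2) holds at the points of $K$. It holds trivially elsewhere. So $Y$ is an ANR. By Lemma~\ref{lem:cohomology}(i), it is a homology $n$-manifold with the homology of $S^n$. Lemma~\ref{lem:ddp} and (R3) show that $Y$ is a manifold. It is simply connected, so $Y\cong S^n$ by (R4).

Each $V_k(a)$ is now a simply connected manifold whose reduced homology is free and concentrated in one degree $j\ge2$. It is therefore homotopy equivalent to a wedge of $j$-spheres, and $\pi_j=H_j$. The inclusion $V_{k+1}(a)\subset V_k(a)$ is zero on $H^j$, hence on $H_j$, and so it is null-homotopic.
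\end{proof}

\subsection{Proof of the realization theorem}\label{subsec:map}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Take the covering $\varpi\colon W'\to W$ of Theorem~\ref{thm:tower}, with $p=n-m$. Apply the construction of Section~\ref{subsec:collapse} to both towers, using the same set $K$. Write $Y$ and $V_k(a)$ for the spaces obtained from $W$, and $X$ and $V_k'(a)$ for those obtained from $W'$. By Proposition~\ref{prop:sphere}, $X$ and $Y$ are $n$-spheres.

The core of $W'$ is $\varpi^{-1}(E)$. Hence $\varpi\times\mathrm{id}$ induces a continuous surjection $f\colon X\to Y$. It is a seven-sheeted covering $X\setminus K\to Y\setminus K$, it is the identity on $K$, and
\begin{equation}\label{eq:preimage}
f^{-1}(V_k(a))=V_k'(a)\qquad(a\in K,\ k\in\Z).
\end{equation}
The fibers of $f$ are finite. By \eqref{eq:preimage}, $f$ is open at the points of $K$, and it is not injective on any neighborhood of such a point. Thus $f$ is a branched covering with $\B_f=K$.
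\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
A branch set is closed in $S^n$, so it is compact and finite-dimensional. It has no isolated points by Lemma~\ref{lem:isolated}. Conversely, $K$ embeds in $S^{2\dim K+1}$ by the Menger--N\"obeling theorem, and Theorem~\ref{thm:top} applies.
\end{proof}

\section{Geometric application II: the metric type of branch sets}\label{sec:metric}

Throughout this section, $f\colon X\to Y$ is the map of Section~\ref{subsec:map}. Call a compatible metric on $Y$ \emph{admissible} if it has the following three properties.
\begin{enumerate}
\item[(A1)] It is Ahlfors $n$-regular.
\item[(A2)] Each ball $B(x,r)$, $r\le\diam Y$, contains a point $z$ with $\dist(z,K)\gtrsim r$.
\item[(A3)] For all $x\in Y$ and $r\le r_0$ there are open sets
\[
B(x,r)\subset V\subset V^*\subset B(x,Cr)
\]
such that either $V=V^*$ is a topological ball in $Y\setminus K$, or $V=V_{k+1}(a)$ and $V^*=V_k(a)$ for some $a\in K$ and $k\in\Z$.
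\end{enumerate}
These properties are bi-Lipschitz invariant. By Proposition~\ref{prop:sphere}, (A3) implies that $Y$ is linearly locally contractible.

\subsection{An auxiliary lemma}

It suffices to metrize the target. The definition of $d_X$ and the estimate \eqref{eq:sheets} below follow \cite[Proposition 3.6 and Theorem 3.16]{GW}.

\begin{lemma}\label{lem:pullback}
Let $d$ be an admissible geodesic metric on $Y$, and put
\[
d_X(x,x')=\inf\{\ell(f\circ\gamma):\gamma\text{ is a path from }x\text{ to }x'\}.
\]
Then $d_X$ is a compatible, geodesic, Ahlfors $n$-regular and linearly locally contractible metric on $X$. The map $f$ is $1$-BLD, has linear dilatation $1$ everywhere, and is an isometry on $\B_f$.
\end{lemma}

\begin{proof}
Every path $\beta$ in $Y$ has a lift starting at any given preimage of its initial point. Indeed, lift $\beta$ separately over each component of $\beta^{-1}(Y\setminus K)$ and use the only possible values on $\beta^{-1}(K)$. The result is continuous by \eqref{eq:preimage}. Lifting geodesics shows that $f(B_X(x,r))=B(f(x),r)$ and that $f$ is an isometry on $\B_f$.

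Let $U(x,r)$ be the component of $f^{-1}(B(f(x),r))$ containing $x$. These sets form a neighborhood basis at $x$. Lifting geodesics that end at $f(x)$, we find
\[
U(x,r)=\bigcup\bigl\{B_X(z,r):z\in U(x,r)\cap f^{-1}(f(x))\bigr\}.
\]
For small $r$ the only such $z$ is $x$. Thus $d_X$ is a compatible metric, and $d_X(x,x')=d(f(x),f(x'))$ for $x'$ near $x$. In particular, the linear dilatation is $1$. For arbitrary $r$, the set $U(x,r)$ is a connected union of at most seven open balls of radius $r$, so
\begin{equation}\label{eq:sheets}
\diam U(x,r)\le14r.
\end{equation}

If $\gamma$ joins $x$ to $x'$, then $d(f(x),f(x'))\le d_X(x,x')\le\ell(f\circ\gamma)$. Summing over partitions gives $\ell(\gamma)=\ell(f\circ\gamma)$. So $f$ is $1$-BLD, and $X$ is a compact length space, hence geodesic.

Let $\mu$ be a regular measure on $Y$, and put $\mu_X(S)=\int\#(S\cap f^{-1}(y))\,d\mu(y)$. Then $\mu_X(B_X(x,r))$ lies between $\mu(B(f(x),r))$ and seven times that number. This proves Ahlfors regularity.

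Finally, take $V$ and $V^*$ from (A3) for the ball $B(f(x),r)$. The connected set $B_X(x,r)$ lies in a component of $f^{-1}(V)$. This component is null-homotopic in $f^{-1}(V^*)$: either it is a ball, or we apply \eqref{eq:preimage} and Proposition~\ref{prop:sphere} for $X$. The homotopy takes place in $U(x,Cr)$, and \eqref{eq:sheets} completes the proof.
\end{proof}

\subsection{A self-similar embedding of the target}

Let $\Phi$ be the diffeomorphism of Theorem~\ref{thm:tower}. On $W\times[0,\infty)$ put
\[
T(w,t)=(\Phi(w),t/2),\qquad P_k=U_k\times[0,2^{-k}].
\]
Then $T(P_k)=P_{k+1}$ lies in the relative interior of $P_k$. The sets $P_k$ exhaust $W\times[0,\infty)$ and intersect in $E\times\{0\}$. Hence $T$ generates a free, properly discontinuous and cocompact action on
\[
\Omega=(W\times[0,\infty))\setminus(E\times\{0\}).
\]

Embed the compact manifold with boundary $\Omega/T$ smoothly in a unit sphere $S^{\nu-1}$, and let $\iota\colon\Omega\to S^{\nu-1}$ be the resulting map. Using a partition of unity, choose a smooth function $\sigma\colon\Omega\to(0,\infty)$ with $\sigma\circ T=\sigma/2$. Put $F=\sigma\iota$ on $\Omega$ and $F=0$ on $E\times\{0\}$. Then $F\colon W\times[0,\infty)\to\R^\nu$ is continuous and proper, it is a smooth embedding on $\Omega$, and
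\begin{equation}\label{eq:F}
F\circ T=F/2,\qquad |F|\approx2^{-k}\ \text{ on }P_k\setminus P_{k+1}.
\end{equation}

Let $\delta(y)=\dist(y,K_0)$ for $y\in\R^m$, and define
\[
\Theta\colon N\to\R^\nu\times\R^m,\qquad\Theta(w,y)=\bigl(F(w,\delta(y)),\,y\bigr).
\]
This map is proper and has the same fibers as $q$. It identifies $Y_0$ with a closed subset of $\R^{\nu+m}$, and $K_0$ with $\{0\}\times K_0$. For $x=\Theta(w,y)$ put $s(x)=|F(w,\delta(y))|$. By \eqref{eq:F} we have $\delta(y)\lesssim s(x)$, and so $s(x)\approx\dist(x,K_0)$.

\begin{lemma}\label{lem:euclid}
The following hold for the Euclidean metric restricted to $Y_0$.
\begin{enumerate}
\item[(i)] Each $x\in Y_0\setminus K_0$ has an open neighborhood in $Y_0\setminus K_0$ that contains $B(x,cs(x))$ and is uniformly bi-Lipschitz equivalent to $B^n(0,s(x))\subset\R^n$, with $x$ corresponding to $0$.
\item[(ii)] For $a\in K_0$ and $k\in\Z$,
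\begin{gather*}
B(a,c2^{-k})\subset V_k(a)\subset B(a,C2^{-k}),\\
\{|x|>C2^k\}\subset V_k(\infty)\cap Y_0\subset\{|x|>c2^k\}.
\end{gather*}
\item[(iii)] Each ball $B(x,r)$ contains a point $z$ with $s(z)\gtrsim r$, and has Hausdorff measure $\mathcal H^n(B(x,r))\approx r^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:F}, the dilate $2^kY_0$ is the space constructed from $2^kK_0$. Our constants will not depend on $K_0$. So we may assume that $x=\Theta(w,y)$, where $(w,\delta(y))$ lies in the closure of $P_0\setminus P_1$, a compact subset of $\Omega$.

Fix a Riemannian metric on $W$. By compactness, there is a uniform $\rho>0$ such that $B(w,\rho)$ is uniformly bi-Lipschitz to a Euclidean ball, and the box
\[
B(w,\rho)\times\{t\ge0:|t-\delta(y)|<\rho\}
\]
lies in $\Omega$ and is mapped by $F$ in a uniformly bi-Lipschitz way. Since $F$ is proper and injective on $\Omega$, the image of the complement of the box stays a definite distance from $F(w,\delta(y))$. As $\delta$ is $1$-Lipschitz, $\Theta$ is uniformly bi-Lipschitz on $B(w,\rho)\times B(y,\rho)$. The image of this product contains a ball of $Y_0$ of definite radius about $x$.

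(ii) If $|y-a|\le2^{-k}$, then $\delta(y)\le2^{-k}$. So $w\in U_k$ if and only if $(w,\delta(y))\in P_k$, and the first line follows from \eqref{eq:F}. The second line is the same computation with $a=0$ and $-k$ in place of $k$.

(iii) For $a\in K_0$, the slice $\Theta(W\times\{a\})$ is connected and unbounded. It contains $a$, and $s(z)=|z-a|$ on it. This gives the first assertion when $x$ is within $r/2$ of $K_0$; otherwise take $z=x$. Combined with (i), it also gives the lower bound for the measure.

The upper bound follows from (i) if $r\le cs(x)$. Otherwise, by (ii), it suffices to estimate $\mathcal H^n(V_k(a))$. For $j\ge k$, consider the part of $V_k(a)$ on which $(w,\delta(y))\in P_j\setminus P_{j+1}$. There $s\approx2^{-j}$, so this part lies within $C2^{-j}$ of an $m$-dimensional ball of radius $2^{-k}$. It is therefore covered by at most $C2^{(j-k)m}$ of the neighborhoods from (i). Since $n>m$, we have $\mathcal H^n(K_0)=0$ and
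\[
\mathcal H^n(V_k(a))\lesssim\sum_{j\ge k}2^{(j-k)m}2^{-jn}\lesssim2^{-kn}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:admissible}
There is an admissible geodesic metric on $Y$ whose restriction to $K$ is bi-Lipschitz equivalent to the metric inherited from $S^m$.
\end{proposition}

\begin{proof}
Give $Y\subset\R^{\nu+m}\cup\{\infty\}$ the chordal metric. We show that it is admissible. Write $\langle x\rangle=1+|x|$. The chordal distance from $x$ to $\infty$ is comparable to $1/\langle x\rangle$. On the Euclidean ball $B(x,\langle x\rangle/2)$, the chordal metric is comparable to $\langle x\rangle^{-2}$ times the Euclidean metric. Consider a chordal ball with center $x$ and radius $r$, and fix a small constant $c_0$.

\smallskip
\textbf{Case 1: $r\le c_0/\langle x\rangle$.} The ball lies between two Euclidean balls of radii comparable to $r'=r\langle x\rangle^2$. Lemma~\ref{lem:euclid}(iii) gives (A1) and (A2) for this ball. If $r'$ is small compared to $s(x)$, a concentric ball in the chart of Lemma~\ref{lem:euclid}(i) gives (A3). Otherwise $x$ lies within $Cr'$ of a point $a\in K_0$, and we use $V_{k+1}(a)\subset V_k(a)$ with $2^{-k}\approx r'$. For $c_0$ small, all these sets lie in $B(x,\langle x\rangle/2)$.

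\smallskip
\textbf{Case 2: $r>c_0/\langle x\rangle$, or $x=\infty$.} The ball lies in the chordal ball of radius $Cr$ about $\infty$. So Lemma~\ref{lem:euclid}(ii) gives (A3), with $a=\infty$. By Lemma~\ref{lem:euclid}(iii), the set where $\langle z\rangle\approx2^j$ has chordal measure at most $C2^{-jn}$. Summing over $2^j\gtrsim1/r$ gives the upper bound in (A1).

Our ball also contains a ball of comparable radius that falls under Case~1. Its center can be taken to be $x$ if $r\lesssim1/\langle x\rangle$. Otherwise take any $z\in Y_0$ with $\langle z\rangle=C/r$, which exists because $Y_0$ is connected and unbounded. This gives (A2) and the lower bound in (A1).

\smallskip
By (M2), the associated length metric is bi-Lipschitz equivalent to the chordal metric. It is therefore admissible, and it is geodesic because $Y$ is compact.
\end{proof}

\subsection{Removing the snowflake}

The next lemma adapts the weight of Semmes \cite{Se93} to $Y$.

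\begin{lemma}\label{lem:weight}
Let $d$ be an admissible geodesic metric on $Y$. Let $d_0$ be a metric on $K$ with $\Lambda^{-1}d^2\le d_0\le\Lambda d^2$. Then $Y$ has an admissible geodesic metric $D$ with $D\approx d_0$ on $K$.
\end{lemma}

\begin{proof}
Put $\Delta=\dist_d(\cdot,K)$ and $D(x,x')=\inf_\gamma\int_\gamma\Delta\,ds$, where $\gamma$ runs over rectifiable paths from $x$ to $x'$.

\smallskip
\textbf{Step 1: $d_0\le16\Lambda D$ on $K$.} Fix $a\in K$ and define
\[
u(z)=\min_{b\in K}\bigl(d_0(a,b)+4\Lambda\,d(z,b)^2\bigr).
\]
By the triangle inequality for $d_0$, we have $u=d_0(a,\cdot)$ on $K$. Let $b$ attain the minimum for $z$, and let $b^*\in K$ be nearest to $z$. Comparing $b$ with $b^*$ gives
\[
4\Lambda\,d(z,b)^2\le d_0(b,b^*)+4\Lambda\Delta(z)^2\le2\Lambda\,d(z,b)^2+6\Lambda\Delta(z)^2.
\]
Hence $d(z,b)\le2\Delta(z)$, and so
\[
u(z')-u(z)\le4\Lambda\,d(z,z')\bigl(4\Delta(z)+d(z,z')\bigr)
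\]
for all $z'$. Summing over fine partitions of a path from $a$ proves the assertion.

\smallskip
\textbf{Step 2: The distance estimate.} Put $h_x(r)=r(\Delta(x)+r)$. We claim that
\begin{equation}\label{eq:D}
D(x,x')\approx h_x(r),\qquad r=d(x,x').
\end{equation}
A geodesic gives the upper bound. Any path from $x$ to $x'$ starts with a subpath of length $\min\{r,\Delta(x)\}/2$, on which $\Delta\ge\Delta(x)/2$. For fixed $\varepsilon>0$, this gives the lower bound when $\Delta(x)\ge\varepsilon r$, and by symmetry when $\Delta(x')\ge\varepsilon r$.

In the remaining case, let $a,a'\in K$ be nearest to $x,x'$. If $\varepsilon\le1/4$, then $d(a,a')\ge r/2$, and Step~1 gives
\[
D(x,x')\ge D(a,a')-2\varepsilon^2r^2\ge\frac{r^2}{64\Lambda^2}-2\varepsilon^2r^2.
\]
Choosing $\varepsilon$ small proves \eqref{eq:D}.

\smallskip
\textbf{Step 3: Admissibility.} By \eqref{eq:D}, $D$ is a compatible metric and $D\approx d^2\approx d_0$ on $K$. It is a length metric by construction, hence geodesic. For $\lambda\ge1$ we have $\lambda h_x(r)\le h_x(\lambda r)\le\lambda^2h_x(r)$. Consequently
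\[
B_d(x,r/C)\subset B_D(x,h_x(r))\subset B_d(x,Cr),
\]
and (A3) passes from $d$ to $D$.

By (A2) for $d$, each ball $B_d(x,r)$ contains a ball of radius $cr$ on which $\Delta\approx\Delta(x)+r$. If $\mu$ is a regular measure for $d$, then $\Delta^n\,d\mu$ therefore gives $B_d(x,r)$ mass comparable to $h_x(r)^n$. This is (A1) for $D$. The center $z$ of the smaller ball satisfies $\dist_D(z,K)\gtrsim\Delta(z)^2\gtrsim h_x(r)$, which is (A2) for $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Clearly (iii) implies (ii). By Lemma~\ref{lem:isolated}, and since subsets of Ahlfors regular spaces are doubling, (ii) implies (i).

If $K\subset S^m$ is perfect and $n\ge m+5$, then Proposition~\ref{prop:admissible} and Lemma~\ref{lem:pullback} give (iii). Now let $(K,d_0)$ be any space satisfying (i). By (M1), we may regard $K$ as a subset of some $S^m$ whose metric is comparable to $d_0^{1/2}$ on $K$. For $n\ge m+5$, apply Proposition~\ref{prop:admissible}, then Lemma~\ref{lem:weight}, and finally Lemma~\ref{lem:pullback}.
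\end{proof}

\subsection{Examples}

\begin{example}[Failure of the Riemann--Hurwitz formula]
Let $f\colon S^n\to S^n$ be a simplicial branched covering of degree $d>1$ in which every branch point is the only point of its fiber. Counting simplices gives $\chi(\B_f)=\chi(S^n)$. By Theorem~\ref{thm:top}, this fails without the simplicial hypothesis: for every $n\ge6$, the branch set can be a closed arc.
\end{example}

\begin{example}[Branch sets with no manifold points]
The pseudo-arc and the Sierpi\'nski carpet are branch sets in $S^n$ for all $n\ge7$. The Menger curve and the solenoids are branch sets for all $n\ge8$. In particular, a connected branch set need not be locally connected, and need not contain an arc.
\end{example}

\begin{example}[Thin and non-Euclidean branch sets]
For a branched covering between Euclidean domains, $\B_f\ne\emptyset$ implies $\mathcal H^{n-2}(f(\B_f))>0$ \cite{MRV71}. Theorem~\ref{thm:metric}, applied to a perfect set $K\subset S^1$ of Hausdorff dimension zero, shows that there is no positive lower bound for the dimension on Ahlfors regular, linearly locally contractible $n$-spheres when $n\ge6$. Applied to a closed ball of the Heisenberg group, it gives a BLD map whose branch set has no bi-Lipschitz embedding into any Euclidean space.
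\end{example}

\end{document}
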